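\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathds 1}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bs}{\mathbf s}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\nospin}{\textnormal{no-spin}}

\title[Metallic ferromagnetism in Hubbard models]{Metallic ferromagnetism in Hubbard models with finite repulsion and finite band gaps}
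\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that saturated ferromagnetism coexists with a Fermi surface in the ground states of a class of multi-band Hubbard models, in every dimension $d\geq2$. The hopping has finite range and may be chosen in an open set, no band is flat, and the on-site repulsion and the band gaps are finite. The result holds in every periodic box and at every filling of the conduction band. The proof is a reduction to the problem without spin. We show that electrons coupled to localised spins can lower their kinetic energy below that of the polarised Fermi sea by at most a constant times the number of singlet bonds.
\end{abstract}

\maketitle

This article is about the ferromagnetism of metals. The question is whether a spin-independent hopping and a spin-independent on-site repulsion can polarise a gas of electrons which remains conducting. The natural setting is the Hubbard model. It is a long-standing problem to find an example in dimension $d\geq2$ with a positive density of conduction electrons, and in which no parameter is infinite. We refer to~\cite[Chap.~11]{Tas20} for an account of the subject.

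The classical rigorous results do not concern such a situation. Nagaoka's theorem~\cite{Nag66} requires an infinite repulsion and a single hole. The theorems of Mielke~\cite{Mie91} and Tasaki~\cite{Tas92} require a flat band. Tasaki~\cite{Tas95,Tas03} later obtained ferromagnetism with dispersive bands and a finite repulsion, but for an insulator. Conducting examples are known in one dimension~\cite{Kub82,TanIdo01}, and at infinite repulsion when each orbital hops along a line~\cite{LiLieWu14}. The closest work is by Tanaka and Tasaki~\cite{TanTas07}. They constructed a multi-band Hubbard model, in any dimension, whose ground states are ferromagnetic and metallic \emph{in the limit where the repulsion and a band gap are both infinite}. In the same limit they later treated a single band with a vanishing density of holes~\cite{TanTas16}. We know of no earlier result in $d\geq2$ where these limits are removed.

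Here we solve the problem with all parameters finite (Theorem~\ref{thm:Hubbard}). As in~\cite{TanTas07}, our models have a lower band which is occupied once, and a partially filled band above it. We prove that all the ground states have maximal total spin and that they are polarised Fermi seas.

Our result has an analogue in the work of Gontier and Lewin on the Hartree-Fock gas~\cite[Thm.~2 and Lem.~4]{GonLew19}. They observed that a positive exchange kernel penalises any two spin frames related by $U\in{\rm SU}(2)$, through the trace inequality $\tr_{\C^2}(JUJU^*)=|U_{11}|^2\leq1$ with $J={\rm diag}(1,0)$. All frames must then coincide, and only a problem without spin remains. We prove a similar reduction for a true many-body Hamiltonian. The deficit $1-|U_{11}|^2$ corresponds to the projection onto the singlet state of two spins.

The new difficulty is the kinetic energy. In~\cite{GonLew19} the frames are attached to momenta, and turning them does not change this energy. Ours are attached to positions and they fluctuate. Both the spin waves and the Fermi sea are gapless, so we must compare their energies at all length scales, without any additive error. This is the content of Theorem~\ref{thm:reduction}, on which everything else rests.

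\section{The Hubbard model and its no-spin counterpart}

\subsection{The Hamiltonian}

Let $d\geq2$, $R\geq3$, $\Lambda=(\Z/R\Z)^d$ and $V=R^d$. Each cell $x\in\Lambda$ contains $2d+3$ sites, labelled $(x,\circ)$ and $(x,i,\pm)$ with $0\leq i\leq d$. We single out the orthonormal orbitals
\begin{align*}
c_x&:=\frac{\delta_{x,0,+}-\delta_{x,0,-}}{\sqrt2},\\
f_x&:=\kappa\Big(\delta_{x,\circ}+\sum_{i=0}^d(\delta_{x,i,+}+\delta_{x,i,-})+\sum_{i=1}^d(\delta_{x-e_i,i,+}-\delta_{x-e_i,i,-})\Big),
\end{align*}
with $\kappa=(4d+3)^{-1/2}$. We call $P_c$ and $P_f$ the projections onto their respective spans. Let $h_0$ be the hopping of amplitude $-1$ between corresponding sites of neighbouring cells. Our hopping matrix is
\begin{equation}\label{eq:h}
h:=h_0-\Delta P_f+G\,(1-P_f-P_c)+h',
\end{equation}
where $\Delta,G>0$ and $h'$ is a small self-adjoint periodic perturbation. It has finite range. For $h'=0$, all the bands have the dispersion $\eps_0(k)=-2\sum_i\cos k_i$, shifted by $-\Delta$ (the $f$ band), by $0$ (the $c$ band), or by $G$ (all the others). The Hubbard Hamiltonian is
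\begin{equation}\label{eq:H}
\boxed{H:=\sum_{r,r',\sigma}h_{rr'}\,a^*_{r\sigma}a_{r'\sigma}+U\,W,\qquad W:=\sum_r n_{r\up}n_{r\dn},}
\end{equation}
where $r,r'$ run over all the sites.

Electrons which all have the same spin do not feel $W$. The lowest energy of $N$ such electrons is
\[
\boxed{E_\nospin(N):=\text{the sum of the $N$ lowest eigenvalues of $h$.}}
\]
We call \emph{polarised Fermi sea} any Slater determinant of up spins which has this energy. For $V<N<2V$ and large $\Delta,G$, it fills the $f$ band and a part of the $c$ band.

\subsection{Electrons coupled to localised spins}

Most of our work concerns a simpler system, in which the $f$ band is replaced by spins. Let $\cH$ be the tensor product of the fermionic Fock space over $\ell^2(\Lambda)\otimes\C^2$ with $(\C^2)^{\otimes\Lambda}$. We write $c_{x\sigma}$ for the annihilation operators, $n_x$ and $\bs_x$ for the number and the spin of the electrons at $x$, and $\bS_x$ for the localised spin $1/2$. For an operator $K$ on $\ell^2(\Lambda)$ we set
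\[
\dG(K):=\sum_{x,y,\sigma}K(x,y)\,c^*_{x\sigma}c_{y\sigma}.
\]
The trace $\Tr K$ is always taken on $\ell^2(\Lambda)$, that is, without spin.

For $a\neq b$, the projection onto the singlet is $Q_{ab}:=\frac14-\bS_a\cdot\bS_b$, and we let $Q_{aa}:=0$. The operator $X_{ab}:=1-2Q_{ab}$ exchanges the two spins. If these are in the states $U_a|\!\up\rangle$ and $U_b|\!\up\rangle$, the expectation of $2Q_{ab}$ is $1-|(U_a^*U_b)_{11}|^2$, which is the deficit of~\cite{GonLew19}. We measure the total misalignment by
\begin{equation}\label{eq:D}
\boxed{\cD:=\sum_{\{a,b\}\text{ neighbours}}Q_{ab}+\sum_{x}Q_x,\qquad Q_x:=\frac{n_x}4-\bs_x\cdot\bS_x\geq0.}
\end{equation}

Let $B\subset\Lambda$ be a cube of side $\ell\leq R$. We call $\cD_B$ the sum of the terms of $\cD$ which are supported in $B$. If $B$ contains $N_B$ electrons, and if $S_B$ is the total spin of these electrons and of the localised spins in $B$, we define
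\[
m_B:=\frac{\ell^d+N_B}2-S_B\in\{0,1,2,\dots\}.
\]

\section{Main results on the ground states}

Throughout the paper, constants are independent of $R$ and of the number of electrons.

\subsection{Misalignment and total spin}

We begin with an elementary fact. Bounds of this type are known for the Heisenberg ferromagnet~\cite{CorGiuSei15}.

\begin{lemma}[Misalignment controls the total spin]\label{lem:spin}
Let $B$ be a cube of side $\ell\leq R$. For $z\in\Z^d$ we have
\begin{equation}\label{eq:path}
\sum_{x\,:\;x,\,x+z\in B}Q_{x,x+z}\leq C|z|^2\,\cD_B,
\end{equation}
where the addition is that of $\Z^d$ if $\ell<R$, and that of $\Lambda$ if $B=\Lambda$. Moreover,
\begin{equation}\label{eq:m}
\sum_{a,b\in B}Q_{ab}\leq C\ell^{d+2}\,\cD_B,\qquad m_B\leq C\ell^2\,\cD_B.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:spin}. In particular, the states with $\cD\Psi=0$ have maximal total spin.

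\subsection{Reduction to the no-spin problem}

We fix once and for all $\beta:=1/100$. We consider smooth real dispersion relations $\eps$ on the Brillouin zone, such that
\begin{equation}\label{eq:DOS}
\big|\{k\,:\,|\eps(k)-\mu|\leq t\}\big|\leq C_\eps\,t^{1-\beta}\qquad\text{for all $\mu\in\mathbb R$ and $t>0$.}
\end{equation}
This holds when the critical points of $\eps$ are non-degenerate. Indeed, at a distance of order $\rho$ from these points the gradient is of order $\rho$, so that this region contributes $O(\rho^{d-2}t)$. The region $\rho\leq\sqrt t$ contributes $O(t^{d/2})$, and a dyadic summation gives $O(t\log(1/t))$ for small $t$. The bound is uniform in a $C^2$ neighbourhood of $\eps_0$.

\begin{theorem}[Reduction to the no-spin problem]\label{thm:reduction}
Let $d\geq2$ and let $\eps$ be smooth and satisfy~\eqref{eq:DOS}. There is a constant $C$ such that, for all $R$ and all $\mu\in[\min\eps,\max\eps]$,
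\begin{equation}\label{eq:reduction}
\boxed{\dG(\eps-\mu)\geq-\Tr(\eps-\mu)_--C\,\cD}
\end{equation}
on $\cH$. It depends only on $d$, on $C_\eps$, and on bounds for finitely many derivatives of $\eps$.
\end{theorem}

Here $e_-=\max(-e,0)$. The Pauli principle alone gives~\eqref{eq:reduction} with twice the trace, since each momentum can be occupied twice. The theorem says that the gain from the second spin state is paid for by singlets.

For classical spins, and electrons which follow them exactly, the explanation is short. The one-particle density matrix is then bounded by a field $p(x)$ of rank-one projections. For $K\geq0$, the expectation of $\dG(K)$ is thus at most $\sum_xK(x,x)\operatorname{tr}_{\C^2}p(x)^2=\Tr K$. This is the argument of Berezin, Li and Yau~\cite{Ber72,LiYau83}. For quantum spins, the same computation leaves a zero-point error proportional to the volume. Replacing it by a multiple of $\cD$ is the purpose of Section~\ref{sec:reduction}.

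\begin{corollary}[Ferromagnetic Kondo-Heisenberg model]\label{cor:Kondo}
Let $C$ be as in Theorem~\ref{thm:reduction}, and let $I,J>C$. For every number $0\leq N\leq V$ of electrons, all the ground states of
\[
\dG(\eps)-J\sum_x\bs_x\cdot\bS_x-I\sum_{\{a,b\}\textnormal{ neighbours}}\bS_a\cdot\bS_b
\]
have the maximal total spin $(N+V)/2$.
\end{corollary}

\begin{proof}
Up to a constant, the Hamiltonian is $\dG(\eps-\mu)+J\sum Q_x+I\sum Q_{ab}$. Choose for $\mu$ the Fermi level of $N$ electrons without spin. By~\eqref{eq:reduction} this operator is at least $-\Tr(\eps-\mu)_-+(\min(I,J)-C)\cD$. The fully polarised Fermi sea has the energy $-\Tr(\eps-\mu)_-$. Every ground state thus satisfies $\cD\Psi=0$, and we apply Lemma~\ref{lem:spin}.
\end{proof}

\subsection{Metallic ferromagnetism}

We now return to the Hamiltonian~\eqref{eq:H}.

\begin{theorem}[Metallic ferromagnetism]\label{thm:Hubbard}
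For every $d\geq2$ there is a constant $C_0$ with the following property. Let
\[
\Delta\geq C_0,\qquad G\geq C_0\Delta,\qquad U\geq C_0\Delta,
\]
and let $r_0\geq1$. There exists $\eta>0$ such that, whenever $h'$ has range at most $r_0$ and matrix elements bounded by $\eta$, we have for all $R\geq3$ and all $V\leq N\leq2V$:
\begin{itemize}
\item the ground state energy of $H$ with $N$ electrons is $E_\nospin(N)$;
\item every ground state has total spin $N/2$;
\item the ground state space is spanned by the polarised Fermi seas and their images under global spin rotations.
\end{itemize}
\end{theorem}

\begin{remark}[The ground states are metallic]
Let $R\to\infty$ with $N/V\to1+\nu$ and $0<\nu<1$. The conduction electrons then form a Fermi sea which occupies the fraction $\nu$ of the Brillouin zone. The charge gap is the spacing between two consecutive eigenvalues in the $c$ band, hence it is $O(1/R)$.
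\end{remark}

\begin{remark}
We have not computed $C_0$. Our proof uses the occupied lower band in an essential way. It does not cover a single partially filled band as in~\cite{Tas03,TanTas16}, nor positive temperatures.
\end{remark}

\section{From electrons to spins: proof of Theorem~\ref{thm:Hubbard}}

In this section we deduce Theorem~\ref{thm:Hubbard} from Theorem~\ref{thm:reduction}. As in the works on flat bands~\cite{Mie91,Tas92}, the repulsion generates a ferromagnetic exchange because the orbitals overlap. Constants denoted by $C$ depend only on $d$, provided that $\eta$ is small enough.

\subsection{Orbitals and effective spins}

For $h'=0$, the two lowest eigenvalues of the Bloch matrix $h(k)$ are simple. They remain so for small $\eta$, and we call them $\eps_f(k)-\Delta$ and $\eps_c(k)$. Projecting the unperturbed eigenvectors onto the new eigenspaces and normalising, we obtain smooth periodic eigenvectors. As $\eta\to0$ they converge in every $C^n$ to the unperturbed ones, and $\eps_f,\eps_c\to\eps_0$. From now on, $f_x$ and $c_x$ denote the corresponding orthonormal Wannier orbitals. Theorem~\ref{thm:reduction} applies to $\eps_c$ with a uniform constant. We call $N_f$ the number of electrons in the $f$ band, and $N_b$ the number of those in the bands above the $c$ band.

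For two orbitals $v,v'$ we introduce the annihilator of a singlet pair
\[
A(v,v'):=a_\up(v)a_\dn(v')+a_\up(v')a_\dn(v).
\]
When $v,v'$ are orthonormal, we have $|A(v,v')|^2=2(n_vn_{v'}/4-\bS_v\cdot\bS_{v'})$, where $|A|^2=A^*A$. We set
\[
\cP:=\sum_x\Big(|A(f_x,f_x)|^2+|A(f_x,c_x)|^2+\sum_{i=1}^d|A(f_x,f_{x+e_i})|^2\Big),\qquad
\cC:=\sum_x(n_{f_x}-1)^2.
\]
For a cube $B$, we write $\cP_B$ and $\cC_B$ for the sums of the terms indexed by cells of $B$ only.

The orbital $f_x$ has four states. We define $\bS_x$ to be the true spin on the two singly occupied states, and to act as a spin $1/2$ on the span of the empty and doubly occupied states. These operators are even. They commute with the $c_{y\sigma}:=a_\sigma(c_y)$, and with each other in different cells. The Fock space is therefore a direct sum of copies of $\cH$, so that Lemma~\ref{lem:spin} and Theorem~\ref{thm:reduction} apply.

Each term of $\cD$ commutes with the projections $(n_{f_x}-1)^2$ and has norm at most one. It is half of the corresponding term of $\cP$ when the $f$ orbitals involved are singly occupied. Hence
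\begin{equation}\label{eq:DPC}
\cD_B\leq C(\cP_B+\cC_B).
\end{equation}
Let $\Pi_B$ be the projection onto the states with $\cC_B=0$ and $m_B=0$. By~\eqref{eq:m} and~\eqref{eq:DPC},
\begin{equation}\label{eq:Pi}
1-\Pi_B\leq C\ell^2(\cP_B+\cC_B).
\end{equation}
The range of $\Pi_B$ is generated, under rotations of the true spins in $B$, by states in which all the $f$ and $c$ electrons of $B$ are up and each $f_x$ is occupied. The following rotation-invariant operators therefore vanish on it:
\begin{itemize}
\item $A(v,v')$, for $v,v'$ among the $f_x$ and $c_x$ with $x\in B$;
\item $T_{xy}:=\sum_\sigma a_\sigma^*(f_x)a_\sigma(f_y)$, for $x\neq y$ in $B$.
\end{itemize}
Since $T_{xy}^*=T_{yx}$, we deduce that
\begin{equation}\label{eq:AT}
\|A(v,v')\Psi\|^2+|\langle T_{xy}\rangle_\Psi|\leq C\ell^2\langle\cP_B+\cC_B\rangle_\Psi.
\end{equation}

\subsection{The repulsion controls the singlets}

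Let $v_r$ be the projection of $\delta_r$ onto the two lowest bands, and $v_r^\perp=\delta_r-v_r$. We have
\[
a_\up(v_r)a_\dn(v_r)=a_{r\up}a_{r\dn}-a_{r\up}a_\dn(v_r^\perp)+a_\dn(v_r)a_\up(v_r^\perp),
\]
and thus $\sum_r|A(v_r,v_r)|^2\leq12(W+N_b)$. When $h'=0$,
\[
v_{x,\circ}=\kappa f_x,\qquad v_{x,0,\pm}=\kappa f_x\pm c_x/\sqrt2,\qquad v_{x,i,\pm}=\kappa(f_x\pm f_{x+e_i})\quad(i\geq1).
\]
By polarisation, each operator $A$ appearing in $\cP$ is a fixed linear combination of at most two of the $A(v_r,v_r)$. This gives $\cP\leq C(W+N_b)$.

When $h'\neq0$, the same identities hold up to a series of operators $A(v,v')$, with $v,v'$ among the $f$ and $c$ orbitals. Its coefficients are $O(\eta)$ and decay faster than any power of the distances from $v$ and $v'$ to $x$. By the Cauchy-Schwarz inequality and~\eqref{eq:AT}, these series add an error $O(\eta^2)(\cP+\cC)$. For $\eta$ small enough we obtain
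\begin{equation}\label{eq:PW}
\cP\leq C(W+N_b)+\Delta^{-1}\cC.
\end{equation}

\subsection{Conclusion}

Let $\mu\in[\min\eps_c,\max\eps_c]$ be a Fermi level for $N-V$ electrons without spin in the $c$ band. We bound the contribution of each band to $H-\mu N$, for $C_0$ large.

By Theorem~\ref{thm:reduction} and~\eqref{eq:DPC}, the $c$ band gives at least $-\Tr(\eps_c-\mu)_--C(\cP+\cC)$. The upper bands give at least $GN_b/2$. In the $f$ band, the hopping amplitudes decay faster than any power, so the off-diagonal part is at least $-C(\cP+\cC)$ by~\eqref{eq:AT}. The diagonal part is $-\Delta'N_f$, with $\Delta':=\Delta+\mu-V^{-1}\Tr\eps_f\in[\Delta/2,2\Delta]$, and
\[
-N_f=-V+\cC-\frac12\sum_x|A(f_x,f_x)|^2\geq-V+\cC-\frac12\cP.
\]
Since $-\Tr(\eps_c-\mu)_--\Delta'V=E_\nospin(N)-\mu N$, we find on the $N$-particle space
\[
H\geq E_\nospin(N)+\Big(\frac\Delta2-C\Big)\cC-(\Delta+C)\cP+\frac G2N_b+UW.
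\]
Inserting~\eqref{eq:PW} and taking $C_0$ large enough, we arrive at
\[
\boxed{H\geq E_\nospin(N)+\cC+\cP+N_b.}
\]
A polarised Fermi sea has the energy $E_\nospin(N)$. This is therefore the ground state energy, and $\cC$, $\cP$ and $N_b$ vanish on every ground state. By~\eqref{eq:Pi} with $B=\Lambda$, the total spin is $N/2$. On the vectors of highest weight, $H$ is the Hamiltonian of free electrons without spin. This gives the last assertion of the theorem.\qed

\section{The Pauli principle for aligned spins: proof of Theorem~\ref{thm:reduction}}\label{sec:reduction}

We multiply $\eps$ by a constant, so that $e:=\eps-\mu$ satisfies $|e|\leq1/2$ and $|\nabla e|\leq1$. It is enough to show that
\begin{equation}\label{eq:goal}
\dG(e_-)\leq\Tr e_-+C\cD.
\end{equation}
We cut the Fermi sea into shells. The shell at depth $t$ is studied in cubes of side slightly larger than $1/t$, and it produces the summable error $Ct^\beta\cD$.

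\subsection{The inequality in a cube}

Let $B$ be a cube of side $\ell$. We identify it with the torus $(\Z/\ell\Z)^d$, in order to define Fourier multipliers on $\ell^2(B)$. Let $\chi_t$ be the multiplier $\1(|e(k)|\leq t)$ on this torus. As $e$ is Lipschitz, \eqref{eq:DOS} gives
\begin{equation}\label{eq:rank}
\chi_t(x,x)=\ell^{-d}\Tr\chi_t\leq Ct^{1-\beta}\qquad\text{for }t\geq1/\ell.
\end{equation}

\begin{proposition}[One shell in one cube]\label{prop:cube}
Let $0<t\leq1$ and $t^{-1}\leq\ell\leq16\,t^{-1-\beta}$, with $\ell\leq R$. Assume either that $8$ divides $\ell$ and $M$ is the cube of side $\ell/2$ concentric with $B$, or that $M=B=\Lambda$. Then, for every operator $K$ on $\ell^2(B)$ with $0\leq K\leq t\chi_t$,
\begin{equation}\label{eq:cube}
\dG(\1_MK\1_M)\leq\Tr(\1_MK\1_M)+Ct^\beta\,\cD_B.
\end{equation}
\end{proposition}

We prove this in Sections~\ref{sec:antiparallel}--\ref{sec:smooth}, after explaining how it implies~\eqref{eq:goal}.

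\subsection{Summing over shells and cubes}

Choose a real $\psi\in C_c^\infty(1/4,1)$ with $\sum_{j\in\Z}\psi(2^jr)^2=1$ for $r>0$. Then
\[
e_-=\sum_{j\geq0}\phi_j^2,\qquad\phi_j:=\sqrt{e_-}\;\psi(2^je_-).
\]
Let $\ell_j$ be the least multiple of $8$ which is at least $2^{j(1+\beta)}$, and let $j_*$ be the first index with $\ell_{j_*}>R$. Proposition~\ref{prop:cube} applies to $K=\sum_{j\geq j_*}\phi_j^2$, with $M=B=\Lambda$ and $t=\min(1,2^{1-j_*})$. It thus remains to prove that
\begin{equation}\label{eq:shell}
\dG(\phi_j^2)\leq\Tr\phi_j^2+C2^{-j\beta}\cD\qquad\text{for }j<j_*.
\end{equation}

Fix such a $j$ and write $t=2^{-j}$, $\ell=\ell_j$ and $\phi=\phi_j$. The derivatives of order $n$ of $\phi$ are $O(t^{-n})$. Its Fourier coefficients therefore satisfy
\begin{equation}\label{eq:decay}
|\check\phi(z)|\leq C_n(1+t|z|)^{-n}\qquad\text{for all }n.
\end{equation}
On any torus, the kernel of the multiplier $\phi$ is the periodisation of $\check\phi$. Let $\varphi_y:=\phi\,\delta_y\in\ell^2(\Lambda)$ and
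\[
\cN(\varphi):=\|\varphi\|^2-\dG(|\varphi\rangle\langle\varphi|).
\]
For $x_0\in\Lambda$, let $B'\subset M\subset B$ be the cubes centred at $x_0$ with sides $\ell/4$, $\ell/2$ and $\ell$. We have
\begin{equation}\label{eq:average}
\Tr\phi^2-\dG(\phi^2)=(4/\ell)^d\sum_{x_0\in\Lambda}\;\sum_{y\in B'}\cN(\varphi_y).
\end{equation}

The $\varphi_y$ have tails outside $B$, and we cannot afford any additive error. We restore the tails step by step. Let $B_0=B$ and let $B_n$ be the concentric cube of side $2^n\ell$. We stop at the first $n_*\geq1$ with $2^{n_*}\ell>R$, for which we put $B_{n_*}=\Lambda$. Define
\[
\cN_0:=\sum_{y\in B'}\cN(\1_M\phi^B\delta_y),\qquad\cN_n:=\sum_{y\in B'}\cN(\1_{B_n}\varphi_y)\quad(1\leq n\leq n_*),
\]
where $\phi^B$ is the multiplier $\phi$ on the torus $B$. Proposition~\ref{prop:cube} with $K=\phi^B\1_{B'}\phi^B$ gives $\cN_0\geq-Ct^\beta\cD_B$. Using~\eqref{eq:decay} with a large exponent, together with $t^{-1-\beta}\leq\ell\leq9t^{-1-\beta}$, we find
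\begin{equation}\label{eq:tails}
\|\cN_n-\cN_{n-1}\|\leq C\ell^d\sum_{|z|\geq2^{n-4}\ell}|\check\phi(z)|\leq C(2^n\ell)^{-d-3}.
\end{equation}

Let $P_n:=\1(m_{B_n}=0)$. These projections decrease with $n$, because a totally symmetric family of spins has totally symmetric subfamilies. The operator $\cN_n$ conserves the number of electrons and the spin in $B_{n'}$ for all $n'\geq n$, so it commutes with $P_{n'}$. Moreover,
\[
P_n\cN_n\geq0.
\]
Indeed, it suffices to check this on vectors of highest weight. All the electrons in $B_n$ are then up, and the inequality is the Pauli principle without spin.

Set $Y_n:=(1-P_n)\cN_n$. We have
\begin{align*}
Y_n&=Y_{n-1}+(P_{n-1}-P_n)\cN_{n-1}+(1-P_n)(\cN_n-\cN_{n-1})\\
&\geq Y_{n-1}-\|\cN_n-\cN_{n-1}\|\,(1-P_n).
\end{align*}
Furthermore, $Y_0\geq-Ct^\beta\cD_B$ since $P_0$ commutes with $\cD_B$, and $\cN_{n_*}\geq Y_{n_*}$. By~\eqref{eq:m} we have $1-P_n\leq m_{B_n}\leq C(2^n\ell)^2\cD_{B_n}$. With~\eqref{eq:tails}, this yields
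\[
\sum_{y\in B'}\cN(\varphi_y)=\cN_{n_*}\geq-Ct^\beta\cD_B-C\sum_{n=1}^{n_*}(2^n\ell)^{-d-1}\cD_{B_n}.
\]
We insert this in~\eqref{eq:average} and use $\sum_{x_0}\cD_{B_n}\leq(2^n\ell)^d\cD$. This proves~\eqref{eq:shell}.

\subsection{Antiparallel electrons near the Fermi surface}\label{sec:antiparallel}

We turn to the proof of Proposition~\ref{prop:cube}. From now on, all positions belong to the torus $B$. We fix a unit vector $\Psi\in\cH$, denote its expectations by $\langle\cdot\rangle$, and put $D:=\langle\cD_B\rangle$. We introduce the vector
\[
u:=\big(\1_M(x)\,c_{x\sigma}\Psi\big)_{x,\sigma}\in\ell^2(B)\otimes\C^2\otimes\cH,
\]
so that $\langle\dG(\1_MK\1_M)\rangle=\langle u,Ku\rangle$.

Let $\tau_a$ exchange the factor $\C^2$ with the localised spin at $a$, and let $q_a:=1-\tau_a$. These operators commute with all operators on $\ell^2(B)$. We have $q_a^2=2q_a$, and $\|q_xu(x)\|^2=4\langle Q_x\rangle$ for $x\in M$.

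We will often change the reference spin. From $q_a=X_{ab}q_bX_{ab}$ we get
\[
q_a=X_{ab}\,q_b-2X_{ab}\,q_b\,Q_{ab}.
\]
For any operator $L$ on $\ell^2(B)$, the Pauli principle applied to $Q_{ab}\Psi$ gives $\|LQ_{ab}u\|^2\leq2\|L\1_M\|_\HS^2\langle Q_{ab}\rangle$. Therefore
\begin{equation}\label{eq:change}
\|Lq_au\|\leq\|Lq_bu\|+6\,\|L\1_M\|_\HS\,\langle Q_{ab}\rangle^{1/2}.
\end{equation}
We also record that
\begin{equation}\label{eq:pathM}
\sum_{x\in M}\langle Q_{x,x+z}\rangle\leq C|z|^2D,
\end{equation}
where the addition and the norm $|z|$ are those of the torus $B$. For $M=\Lambda$ this is~\eqref{eq:path}. Otherwise, $x+z$ can wrap around only if $|z|\geq\ell/4$. In that case we apply~\eqref{eq:path} to at most $2^d$ vectors of length $O(\ell)$.

\subsubsection*{Windows}
For $1/\ell\leq s\leq1$, let $\theta^s$ be the real function on $B$ with $\sum_x\theta^s(x)^2=1$ whose Fourier coefficient at $2\pi j/\ell$ is proportional to
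\[
\prod_{i=1}^d\max(n+1-|j_i|,0),\qquad n=\big\lfloor s\ell/(2\pi\sqrt d)\big\rfloor.
\]
Its Fourier transform is supported in $\{|k|\leq s\}$, and
\begin{equation}\label{eq:window}
\theta^s(x)^2\leq Cs^d,\qquad\sum_x|x|^2\,\theta^s(x)^2\leq Cs^{-2}.
\end{equation}
The first bound is the Cauchy-Schwarz inequality. The second follows from Plancherel's identity and $|x_i|\leq\ell\,|1-{\rm e}^{2\pi{\rm i}x_i/\ell}|$.

We write $\theta_a^s$ for the multiplication by $\theta^s(\cdot-a)$. Then $\sum_a(\theta_a^s)^2=1$ and, since $|\nabla e|\leq1$, we have $\chi_r\theta_a^s=\chi_r\theta_a^s\chi_{r+s}$. For every vector $F$, this implies
\begin{equation}\label{eq:sandwich}
\|\chi_rF\|^2\leq\sum_a\|\chi_{r+s}\theta_a^sF\|^2\leq\|\chi_{r+2s}F\|^2.
\end{equation}
For the first inequality, write $\chi_rF=\chi_r\sum_a\theta^s_a(\chi_{r+s}\theta^s_aF)$ and note that $(F_a)\mapsto\sum_a\theta^s_aF_a$ is a contraction.

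By Lemma~\ref{lem:spin}, one expects at most $Cs^{-2}D$ electrons to be antiparallel to a spin at distance $1/s$. The next lemma says that only a fraction of about $s$ of that amount can lie in a shell of width $s$.

\begin{lemma}[Antiparallel electrons in a shell]\label{lem:shell}
For $1/\ell\leq s\leq1$,
\[
\Phi(s)^2:=\sum_a\|\chi_{2s}\theta_a^sq_au\|^2\leq Cs^{-1-\beta}D.
\]
\end{lemma}

\begin{proof}
For $s>1/3$ we drop $\chi_{2s}$ and apply~\eqref{eq:change} at each $x\in M$, with $b=x$. Together with~\eqref{eq:pathM} and~\eqref{eq:window}, this gives
\[
\Phi(s)^2\leq C\sum_{x\in M}\sum_a\theta^s(x-a)^2\langle Q_x+Q_{xa}\rangle\leq CD.
\]
Let now $s\leq1/3$. By~\eqref{eq:sandwich},
\[
\Phi(s)^2\leq\sum_{a,b}\|\chi_{5s}\theta_b^{3s}\theta_a^sq_au\|^2.
\]
We replace $q_a$ by $q_b$, using~\eqref{eq:change} and Minkowski's inequality. The main term is controlled by the second half of~\eqref{eq:sandwich}:
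\[
\sum_{a,b}\|\chi_{5s}\theta_a^s\theta_b^{3s}q_bu\|^2\leq\sum_b\|\chi_{6s}\theta_b^{3s}q_bu\|^2=\Phi(3s)^2.
\]
By~\eqref{eq:rank}, the square of the error is at most
\[
Cs^{1-\beta}\sum_{x\in M}\sum_{a,b}\theta^s(x-a)^2\,\theta^{3s}(x-b)^2\,\langle Q_{ab}\rangle\leq Cs^{-1-\beta}D.
\]
Here we used $Q_{ab}\leq8(Q_{xa}+Q_{xb})$, which is~\eqref{eq:triangle} below, and then~\eqref{eq:pathM} and~\eqref{eq:window}. We have shown that
\[
\Phi(s)\leq\Phi(3s)+Cs^{-(1+\beta)/2}D^{1/2}.
\]
Iterating gives a geometric series, and the lemma follows.
\end{proof}

\subsection{Smoothing the spin frame}

We choose a scale $1/s$ slightly shorter than $1/t$, and we average the localised spins on this scale:
\[
s:=t^{1-6\beta},\qquad\theta_a:=\theta_a^s,\qquad p:=\sum_a\theta_a^2\,\tau_a,\qquad q:=1-p=\sum_a\theta_a^2\,q_a.
\]

\begin{lemma}[Insertion of the averaged frame]\label{lem:insert}
We have
\[
\langle u,Ku\rangle\leq\langle pu,Kpu\rangle+Ct^\beta D.
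\]
\end{lemma}

\begin{proof}
Since $K-pKp=qK+Kq-qKq\leq qK+Kq$, we have to estimate
\[
2\langle u,qKu\rangle=\sum_a\langle\theta_aq_au,\theta_aq_aKu\rangle.
\]
The vector $\theta_aq_aKu$ is in the range of $\chi_{t+s}\leq\chi_{2s}$. Hence
\begin{equation}\label{eq:CS}
2|\langle u,qKu\rangle|\leq\Phi(s)\Big(\sum_a\|\theta_aKq_au\|^2\Big)^{1/2}.
\end{equation}
In the last factor we pass to a single reference spin $b$. We have $\|\theta_aK\|_\HS^2\leq Ct^{3-\beta}$ by~\eqref{eq:rank}, so that~\eqref{eq:change} gives
\[
\sum_a\|\theta_aKq_au\|^2\leq2t^2\|\chi_tq_bu\|^2+Ct^{3-\beta}\sum_a\langle Q_{ab}\rangle.
\]
By~\eqref{eq:sandwich} and again~\eqref{eq:change},
\[
\|\chi_tq_bu\|^2\leq\sum_a\|\chi_{2t}\theta_a^tq_bu\|^2\leq2\Phi(t)^2+Ct^{1-\beta}\sum_a\langle Q_{ab}\rangle.
\]
We average over $b\in B$, and use~\eqref{eq:m}, Lemma~\ref{lem:shell} and the bounds on $\ell$. The result is
\[
\sum_a\|\theta_aKq_au\|^2\leq Ct^{3-\beta}\ell^2D\leq Ct^{1-3\beta}D.
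\]
Since $\Phi(s)^2\leq Ct^{-1+5\beta}D$, the right side of~\eqref{eq:CS} is at most $Ct^\beta D$.
\end{proof}

\subsection{The Pauli principle in a smooth frame}\label{sec:smooth}

The frame $p$ has few Fourier modes, whereas a shell contains many electrons. The observables to which these modes couple therefore almost commute. The following lemma makes use of this fact. It is in the spirit of the sharp G\aa rding inequality.

\begin{lemma}[Pauli principle with few operator coefficients]\label{lem:few}
Let $K\geq0$ on $\ell^2(B)$, and let $L_1,\dots,L_n$ be contractions from $\ell^2(B)\otimes\C^2$ to $\ell^2(B)$. Let $\widehat K_{ij}$ be the second quantisation of $K_{ij}:=L_i^*KL_j$. Then, for all $\Psi_1,\dots,\Psi_n\in\cH$,
\[
\sum_{i,j}\langle\Psi_i,\widehat K_{ij}\Psi_j\rangle\leq\sum_{i,j}\operatorname{tr}(K_{ij})\langle\Psi_i,\Psi_j\rangle+2n^2\|K\|_\HS\sum_i\|\Psi_i\|^2,
\]
where $\operatorname{tr}$ is the trace on $\ell^2(B)\otimes\C^2$.
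\end{lemma}

\begin{proof}
We may assume that $K\neq0$. Write $K_{ij}=\sum_\alpha|g_{\alpha i}\rangle\langle g_{\alpha j}|$ with $g_{\alpha i}=L_i^*K^{1/2}\delta_\alpha$. Then
\[
F_{ij}:=\operatorname{tr}(K_{ij})-\widehat K_{ij}=\sum_\alpha c(g_{\alpha j})\,c^*(g_{\alpha i}),
\]
and we need a lower bound on the block matrix $F$. The transposed block matrix, $T_{ij}:=F_{ji}$, is non-negative. The norm of a second quantisation is at most the trace norm of the one-body operator, so
\[
\|[T_{ij},T_{kl}]\|\leq\omega:=2\|K\|_\HS^2.
\]
Let $Z:=(T+\delta)^{1/2}$ with $\delta>0$. For an operator $Y$ on $\cH$, acting diagonally, we have $Z[Z,Y]+[Z,Y]Z=[T,Y]$. Hence $[Z,Y]=\int_0^\infty{\rm e}^{-rZ}[T,Y]{\rm e}^{-rZ}\,{\rm d}r$, and
\[
\|[Z,Y]\|\leq\frac n{2\sqrt\delta}\max_{i,j}\|[T_{ij},Y]\|.
\]
Applying this first with $Y=T_{kl}$ and then with $Y=Z_{kl}$, we obtain $\|[Z_{ij},Z_{kl}]\|\leq n^2\omega/(4\delta)$. Finally,
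\[
F_{ij}+\delta\,\delta_{ij}=\sum_kZ_{jk}Z_{ki}=\sum_kZ_{ik}^*Z_{jk}+\sum_k[Z_{jk},Z_{ki}].
\]
The first block matrix on the right is non-negative. The second has norm at most $n^4\omega/(4\delta)$. The choice $\delta=n^2\sqrt\omega/2$ gives $F\geq-n^2\sqrt\omega$.
\end{proof}

Let $N_\dn$ be the number of down spins in $B$, counting both the electrons and the localised spins.

\begin{lemma}[Pauli principle in the averaged frame]\label{lem:smooth}
We have
\[
\langle pu,Kpu\rangle\leq\Tr(\1_MK\1_M)+Ct^\beta\ell^{-2}\langle N_\dn\rangle.
\]
\end{lemma}

\begin{proof}
Let $g:=(\theta^s)^2$, a probability distribution with $\|g\|_\infty\leq Cs^d$, and let $g_a:=g(\cdot-a)$. With $n_a^\dn=S_a^-S_a^+$ and $n_a^\up=1-n_a^\dn$, we have
\[
p(x)=\begin{pmatrix}1-\nu(x)&w(x)^*\\w(x)&\nu(x)\end{pmatrix},\qquad\nu(x):=\sum_ag_a(x)n_a^\dn,\quad w(x):=\sum_ag_a(x)S_a^+.
\]
We treat the two components of $pu$ separately.

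\medskip

\noindent\emph{The up component.} For $x\in M$ it equals $\psi_x\Psi$, where $\psi_x:=(1-\nu(x))c_{x\up}+w(x)^*c_{x\dn}$. Since $\sum_{x,y\in M}K(x,y)\psi_y\psi_x^*\geq0$, we may replace $\psi_x^*\psi_y$ by the anticommutator, for an upper bound. The latter is
\[
\{\psi_x^*,\psi_y\}=\delta_{xy}\big((1-\nu)^2+w^*w\big)(x)+\sum_ag_a(x)g_a(y)\sum_{\sigma,\sigma'}c^*_{x\sigma}(\Xi_a)_{\sigma\sigma'}c_{y\sigma'},
\]
with
\[
\Xi_a:=\begin{pmatrix}0&-S_a^-\\-S_a^+&n_a^\up-n_a^\dn\end{pmatrix}.
\]
The self-adjoint operator $\Xi_a$ has norm less than $2$. It vanishes when the electron and the spin at $a$ are both up. Its contribution is thus
\[
\sum_a\langle g_au,K\Xi_ag_au\rangle\leq2t\sum_a\big(\|g_au_\dn\|^2+\|g_an_a^\dn u\|^2\big)\leq4t\|g\|_\infty\langle N_\dn\rangle.
\]
We used that $\sum_ag_a(x)^2=\|g\|_2^2\leq\|g\|_\infty$ and that a site carries at most two electrons. Therefore
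\begin{equation}\label{eq:up}
\|K^{1/2}(pu)_\up\|^2\leq\sum_{x\in M}K(x,x)\big\langle((1-\nu)^2+w^*w)(x)\big\rangle+Cts^d\langle N_\dn\rangle.
\end{equation}

\medskip

\noindent\emph{The down component.} It equals $\1_M(x)\big(c_{x\up}w(x)+c_{x\dn}\nu(x)\big)\Psi$. We expand
\[
w(x)=\sum_k{\rm e}^{{\rm i}k\cdot x}w_k,\qquad\nu(x)=\sum_k{\rm e}^{{\rm i}k\cdot x}\nu_k,
\]
where only momenta with $|k|\leq2s$ occur. We apply Lemma~\ref{lem:few} with the $n\leq C(s\ell)^d$ indices $i=(k,\sigma)$, and with
\[
(L_{k\sigma}F)(x)=\1_M(x){\rm e}^{{\rm i}k\cdot x}F(x,\sigma),\qquad\Psi_{k\up}=w_k\Psi,\qquad\Psi_{k\dn}=\nu_k\Psi.
\]
By convexity we have $w^*w\leq\nu$ and $\nu^2\leq\nu$. Plancherel's identity then gives
\[
\sum_i\|\Psi_i\|^2=\ell^{-d}\sum_x\big\langle(w^*w+\nu^2)(x)\big\rangle\leq2\ell^{-d}\langle N_\dn\rangle.
\]
We conclude that
\begin{equation}\label{eq:down}
\|K^{1/2}(pu)_\dn\|^2\leq\sum_{x\in M}K(x,x)\big\langle(w^*w+\nu^2)(x)\big\rangle+Cn^2\ell^{-d}\|K\|_\HS\langle N_\dn\rangle.
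\end{equation}

\medskip

\noindent\emph{The sum.} The main terms of~\eqref{eq:up} and~\eqref{eq:down} combine into
\begin{equation}\label{eq:rearrangement}
(1-\nu)^2+\nu^2+2w^*w=1-2\sum_{a,b}g_ag_b\,Q_{ab}+2\sum_ag_a^2\,n_a^\dn\leq1+2\|g\|_\infty\nu.
\end{equation}
This is an averaged, quantum analogue of the trace inequality of~\cite{GonLew19}: misaligned frames can only lower the left side. As $K(x,x)\leq t$, the last term in~\eqref{eq:rearrangement} contributes at most $Cts^d\langle N_\dn\rangle$.

It remains to count powers of $t$. We have $n\leq Ct^{-7d\beta}$ and, by~\eqref{eq:rank}, $\|K\|_\HS\leq Ct^{(3-\beta)/2}\ell^{d/2}$. Using $t^{-1}\leq\ell\leq16t^{-1-\beta}$, we find
\[
\ell^2\cdot ts^d\leq Ct^{\,d-1-(6d+2)\beta},\qquad\ell^2\cdot n^2\ell^{-d}\|K\|_\HS\leq Ct^{\frac{d-1}2-(14d+\frac52)\beta}.
\]
Both exponents exceed $\beta=1/100$, because $d\geq2$.
\end{proof}

We can now conclude.

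\begin{proof}[Proof of Proposition~\ref{prop:cube}]
Both sides of~\eqref{eq:cube} commute with $N_B$ and with the rotations of all the spins in $B$. It is therefore enough to test the inequality on vectors $\Psi$ of highest weight, with definite values of $N_B$ and $S_B$. For such vectors,
\[
\langle N_\dn\rangle=\langle m_B\rangle\leq C\ell^2D
\]
by~\eqref{eq:m}. The inequality follows from Lemmas~\ref{lem:insert} and~\ref{lem:smooth}.
\end{proof}

This completes the proofs of Theorems~\ref{thm:reduction} and~\ref{thm:Hubbard}.

\appendix
\section{Proof of Lemma~\ref{lem:spin}}\label{app:spin}

Consider any spins $a=a_0,a_1,\dots,a_n=b$. The exchange $X_{ab}$ is a product of the exchanges $X_{a_{i-1}a_i}$, each of which is used at most twice. For unitaries we have $\|(1-U_1\cdots U_k)\Psi\|\leq\sum_i\|(1-U_i)\Psi\|$. Hence $\|Q_{ab}\Psi\|\leq2\sum_i\|Q_{a_{i-1}a_i}\Psi\|$, and
\begin{equation}\label{eq:triangle}
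Q_{ab}\leq4n\sum_{i=1}^nQ_{a_{i-1}a_i}.
\end{equation}
We join $x$ to $x+z$ by changing one coordinate after the other. This path stays in $B$ and has $|z|_1$ bonds. As $x$ varies, each bond is used at most $|z|_1$ times, which proves~\eqref{eq:path}. Summing over $z$ gives the first bound in~\eqref{eq:m}.

For the second bound we fix $N_B$ and work in first quantisation. The cube then contains $n=\ell^d+N_B$ spins $1/2$, and
\[
\sum_{i<j}Q_{ij}=\frac12\Big(\frac n2\Big(\frac n2+1\Big)-S_B(S_B+1)\Big)=\frac{m_B(n+1-m_B)}2\geq\frac{\ell^d\,m_B}4.
\]
Fix the positions of the electrons, and let $a(i)$ be the localised spin which sits at the same site as the spin $i$. By~\eqref{eq:triangle},
\[
Q_{ij}\leq12\big(Q_{i\,a(i)}+Q_{a(i)a(j)}+Q_{a(j)\,j}\big).
\]
Each site carries at most three spins, and $\sum_iQ_{i\,a(i)}=\sum_{x\in B}Q_x$. Therefore
\[
\sum_{i<j}Q_{ij}\leq C\ell^d\sum_{x\in B}Q_x+C\sum_{a,b\in B}Q_{ab}\leq C\ell^{d+2}\cD_B,
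\]
which ends the proof.\qed

\end{document}
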